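\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tcolorbox,hyperref}
\newtcolorbox{graybox}{colback=gray!12,colframe=gray!12}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\none}{\operatorname{none}}
\newcommand{\all}{\operatorname{all}}
\newcommand{\eps}{\varepsilon}

\title{Approximating Shortest Common Superstring Below Factor Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Shortest Common Superstring problem (SCS) asks for a string of minimum length in which each of the given strings occurs. In 2026, Chukhin, Kulikov, Mihajlin, and Smal lowered its approximation ratio to $7/3$, and a preprint of OpenAI then lowered it to $2$. We show that $2$ is not the limit: SCS has a deterministic polynomial-time $1.99$-approximation.

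The new ingredient is a linear program over pieces of a superstring. For any cycle of a cycle cover, either one piece of an optimal superstring contains all strings of the cycle, or at least two pieces meet the cycle. In the first case, buying that piece makes the cycle unnecessary. In the second, there are two opportunities to connect the cycle for free. Hence, a suitable fraction of the pieces saves more than it costs. If no cycle of an optimal cycle cover has minimum overlap larger than its period, this gives ratio $1.85$.
\end{abstract}

\section{The Factor-Two Barrier for Shortest Common Superstring}

An instance of the Shortest Common Superstring problem (SCS) is a finite set of strings, and a solution is a string in which all of them occur. The goal is to minimize the length of the solution. Blum et al.~\cite{BJLTY94} proved that the problem is MAX SNP-hard and gave a $3$-approximation. A long line of work based on cycle covers brought the ratio to $2.5$~\cite{Sweedyk99}, $2.479$~\cite{Mucha13}, and $2.466$~\cite{EMV23}. Chukhin, Kulikov, Mihajlin, and Smal~\cite{CKMS26} reached $7/3$ by determining the best coefficient in the underlying cycle-cover inequality.

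For decades, the target was $2$, the ratio conjectured for the greedy algorithm~\cite{TU88}. The ratio of the greedy algorithm is now known to lie between $2.4$ and $3$~\cite{CGH26,CKMS26}. The target itself was reached by a different algorithm in a preprint of OpenAI~\cite{OpenAI26}. It constructs cycles of total cost at most the optimum and then spends the same amount again on connecting them. To our knowledge, this is the best ratio to date.

\subsection*{Our Contribution}

We give an algorithm whose ratio is smaller than $2$.

\begin{theorem}\label{thm:main}
SCS has a deterministic polynomial-time $1.99$-approximation algorithm.
\end{theorem}

The idea is easiest to see on an ordinary cycle cover. In Section~\ref{sec:pieces}, it gives ratio $1.85$ for instances whose cycles are not too repetitive (Theorem~\ref{thm:simple}). Sections~\ref{sec:periodic} and~\ref{sec:algorithm} handle arbitrary instances.

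The treatment of repetitive cycles builds on~\cite{OpenAI26}. From there we take the passage from occurrence counts to ordered periodic layers (Lemmas~\ref{lem:window} and~\ref{lem:counts}), the counting rule behind Lemma~\ref{lem:host}, and the scheme of attaching layers by links, serving several layers at one host, and opening cycles of links. We need different connection lemmas, since our connections must become cheaper when some cycles are removed or connected for free. We prove everything that we use from that preprint.

Viewing SCS as a set cover problem goes back to Li~\cite{Li90}. Cutting an optimum into bounded components and sampling them from a linear program is familiar from the Steiner tree problem~\cite{BD97,BGRS13}.

\section{Known Technical Results}

This section collects the notation and the known tools. The gray boxes contain examples and intuition; no proof depends on them.

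Let $\mathcal S$ be the set of \emph{inputs} and let $\OPT$ be the length of its shortest superstring. We may assume that the inputs are nonempty and that none of them occurs in another. Let $V$ be the set of all substrings of the inputs. We often use the following consequence:
\begin{equation}\label{eq:maximal}
\text{no input is a proper substring of a string from }V.
\end{equation}

\subsection{The Hierarchical Graph}

The vertices of the \emph{hierarchical graph}~\cite{GKM14,GKL19} are strings, including the empty string $\eps$. An \emph{up edge} appends a letter and costs $1$. A \emph{down edge} deletes the first letter and costs $0$.

Suppose that a family of closed walks has a connected union that contains $\eps$ and all inputs. Follow an Euler tour of this union from $\eps$ and write down the appended letters. The current vertex is always a suffix of what has been written. Thus, we get a superstring whose length is the total cost of the walks. Our algorithms construct such families, and we call a part of a family \emph{rooted} if it is connected to $\eps$.

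To \emph{root a string} $y$ is to add the closed walk of cost $|y|$ that goes from $\eps$ to $y$ through its prefixes and returns through its suffixes. Also, for any string $P$, there is a closed walk of cost $|P|$ through $\eps$ and all inputs occurring in $P$. Indeed, these occurrences are not nested, so they can be visited from left to right.

\subsection{Cycle Covers}

The \emph{overlap} $\operatorname{ov}(s,t)$ is the longest proper suffix of $s$ that is a proper prefix of $t$. A \emph{cycle cover} partitions $\mathcal S$ into cyclic sequences. For a cycle $C$, let $w(C)$ be the sum of $|s|-|\operatorname{ov}(s,t)|$ over its consecutive pairs $(s,t)$, and let $o(C)$ be the smallest length of their overlaps. A cycle cover $\mathcal C$ minimizing $W=\sum_C w(C)$ can be found in polynomial time, and $W\le\OPT$~\cite{BJLTY94}.

In the hierarchical graph, $C$ is a closed walk of cost $w(C)$ through its strings and their overlaps. It can be rooted at cost $o(C)$. The inequality of~\cite{CKMS26} states that $\sum_C o(C)\le\OPT+W$, and the coefficient of $W$ is optimal.

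\begin{graybox}
The cycle $(\mathtt{abca},\mathtt{bcab},\mathtt{cabc})$ is the closed walk
\[\mathtt{abc}\to\mathtt{abca}\to\mathtt{bca}\to\mathtt{bcab}\to\mathtt{cab}\to\mathtt{cabc}\to\mathtt{abc}\]
of cost $3$. Rooting $\mathtt{abc}$ costs another $3$ and yields the superstring $\mathtt{abcabc}$.
\end{graybox}

\subsection{Properties of Periodic Texts}

A \emph{text} is a periodic map $A$ from $\mathbb Z$ to the alphabet. By the \emph{period} of a text we mean its least period. Two texts are \emph{equivalent} if one is a shift of the other. An interval $[i,j)$ spells the string $A[i,j)$, and we identify the two when the text is clear.

\begin{lemma}[\cite{FW65}]\label{lem:fw}
Two unequal texts of periods $p$ and $q$ agree on fewer than $p+q$ consecutive positions. If $p=q$, they agree on fewer than $p$ consecutive positions.
\end{lemma}

In particular, a common substring of inequivalent texts is shorter than $p+q$. Also, the occurrences in a text of period $p$ of a string of length at least $p$ differ by multiples of $p$.

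The next lemma is a variant of the rotation lemmas of~\cite{BJJ97,Mucha13}.

\begin{lemma}\label{lem:rotation}
Every text $A$ of period $p$ can be shifted so that, for some integer $0\le c\le p/2$, the following hold.
\begin{enumerate}
\item[(a)] The string $A[0,p)$ has no period smaller than $p$.
\item[(b)] If $A[0,n)$ occurs in a text of period $p'$ inequivalent to $A$, then $n<p'+c$.
\item[(c)] If $1\le h\le c$ and a length-$n$ prefix of $A[c-h,c+h)$ occurs in a text of period $p'$, then $n<p'+h$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p=1$, take $c=0$. Otherwise, write the lexicographically least and greatest rotations of a period as $\alpha\beta$ and $\beta\alpha$. Reversing the order of the alphabet if necessary, assume that $c=|\alpha|\le p/2$. Shift $A$ so that $A[0,p)=\alpha\beta$. Each of the two rotations is a Lyndon word for one of the two orders, so neither has a period smaller than $p$. This gives (a).

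The string $\alpha$ occurs only at multiples of $p$. Indeed, another rotation $\alpha\gamma$ would have $\gamma>\beta$, and hence $\gamma\alpha>\beta\alpha$. If $n\ge p'+c$ in (b), then $\alpha$ occurs at position $p'$. So $p$ divides $p'$, and the two texts are equivalent, a contradiction.

If $n\ge p'+h$ in (c), then $p'\le h<p$ and $A[c-p',c)=A[c,c+p')$. Thus, $\beta\alpha=A[c,c+p)$ starts and ends with the same $p'$ letters and has period $p-p'$, a contradiction.
\end{proof}

\subsection{Loops and Occurrence Counts}

A \emph{sweep} of a text is a sequence of intervals, called \emph{windows}, in which each step advances one end of the interval by one. It spells a walk in the hierarchical graph, whose cost is the total advance of the right end. A sweep \emph{covers} an interval if some window contains it.

A \emph{loop} on a text of period $p$ is given by a nondecreasing function $z\colon\mathbb Z\to\mathbb Z$ with $z(i)>i$ and $z(i+p)=z(i)+p$. It is the sweep with windows
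\[[i,j),\qquad z(i-1)\le j\le z(i),\]
and we also view it as a closed walk of cost $p$. (Loops are called layers in~\cite{OpenAI26}.) A loop covers $[i,j)$ exactly when $j\le z(i)$. If $[i,j)$ is a window, then every window has a translate inside $[i,j+p)$. Hence, the lengths of the windows differ by at most $p$.

\begin{lemma}[cf.~\cite{OpenAI26}]\label{lem:window}
Let $Q$ be a loop, or a finite sweep that starts and ends with empty windows. If $Q$ covers a nonempty interval $s\subseteq[a,b)$ but does not cover $[a-1,b+1)$, then it has a window $y$ with $s\subseteq y\subseteq[a,b)$.
\end{lemma}

\begin{proof}
The windows containing $s$ are consecutive. The first one ends where $s$ ends, and the last one starts where $s$ starts. Let $y$ be the first of them whose left end is at least $a$. If it is the very first one, we are done. Otherwise, its predecessor starts at $a-1$ and has the same right end, which is therefore at most $b$.
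\end{proof}

A sweep with a window $[a,b)$ never covers $[a-1,b+1)$. So the second hypothesis holds whenever $[a,b)$ is a window of a loop that covers everything $Q$ covers.

\begin{lemma}[\cite{OpenAI26}]\label{lem:counts}
Let $m$ be a nonnegative integer function on nonempty strings that vanishes outside $V$ and satisfies $m(v)\ge\sum_a m(av)$ and $m(v)\ge\sum_a m(va)$, where $a$ ranges over letters. In time polynomial in the input size and $\sum_a m(a)$, one can find loops with the following properties.
\begin{enumerate}
\item[(a)] Their periods sum to $\sum_a m(a)$.
\item[(b)] Every nonempty string $v$ has exactly $m(v)$ covered occurrences, where the occurrences on each loop are counted modulo its period.
\item[(c)] Loops with equivalent texts have the same text, and their functions are ordered pointwise: $z_0\ge z_1\ge\dotsb$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $m(v)-\sum_a m(av)$ copies of the up edge into $v$ and $m(v)-\sum_a m(va)$ copies of the down edge out of $v$. The in-degree and the out-degree of a nonempty $v$ both equal $m(v)-\sum_{a,b}m(avb)$. Then $\eps$ is balanced too, and the edges split into closed walks.

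Repeating a closed walk of cost $n$ in both directions gives a sweep of a text whose period $p$ divides $n$. An occurrence of $v$ is covered exactly when the up step reaching its right end enters a window with suffix $v$. By telescoping, there are $m(v)$ up edges into strings with suffix $v$. So $v$ has $m(v)$ covered occurrences, counted modulo the cost of each walk, and the total cost is $\sum_a m(a)$.

Align equivalent texts. For a walk as above, let $z(i)$ be the largest right end of a window starting at $i$, and form the $n/p$ functions $i\mapsto z(i+rp)-rp$, $0\le r<n/p$. Collect these functions over all walks with the same text and sort their values at each $i$. Replacing $i$ by $i+p$ adds $p$ to the multiset of values, so the sorted functions define loops. Sorting preserves the number of values that are at least $j$, and hence the counts.
\end{proof}

\begin{graybox}
For $\mathcal S=\{\mathtt{aaaa}\}$ and $m(\mathtt a^j)=5-j$, $1\le j\le4$, we get four loops of period $1$. The lengths of their windows are $\{4,3\}$, $\{3,2\}$, $\{2,1\}$, and $\{1,0\}$. The ordinary cycle cover consists of the first loop only.
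\end{graybox}

\section{Covering by Pieces}\label{sec:pieces}

In this section, we introduce the linear program and apply it to an optimal cycle cover $\mathcal C$.

\begin{theorem}\label{thm:simple}
In deterministic polynomial time, one can find a superstring of length at most
\[1.85\OPT+0.71\sum_{C\in\mathcal C}\max\{0,\,o(C)-w(C)\}.\]
\end{theorem}

Put $K=1600$. A \emph{piece} is a string all of whose positions are covered by at most $K+1$ occurrences of inputs. It is determined by these inputs and their offsets, so all pieces can be listed in polynomial time.

\begin{lemma}\label{lem:pieces}
There is a set of pieces of total length at most $(1+2/K)\OPT$ such that every input occurs in one of them.
\end{lemma}

\begin{proof}
Fix one occurrence of each input in an optimal superstring. These intervals cover it. Let $I_1,\dotsc,I_M$ be an inclusion-minimal covering subfamily, ordered from left to right. No position lies in three of its intervals, so $\sum_j|I_j|\le2\OPT$. Choose a residue class of indices modulo $K$ whose intervals have total length at most $2\OPT/K$. Split the sequence at these indices, putting each splitting interval into both adjacent parts.

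The union of each part is a piece, and their total length is at most $(1+2/K)\OPT$. Since occurrences of inputs are not nested, every fixed occurrence is one of the $I_j$ or lies in some $I_j\cup I_{j+1}$.
\end{proof}

For a nonempty set $X\subseteq\mathcal S$, a piece \emph{meets} $X$ if some string of $X$ occurs in it, and \emph{contains} $X$ if all of them do. For a family $\mathcal X$ of such sets, let $\LP(\mathcal X)$ be the program
\[
\text{minimize }\sum_P|P|f_P\quad\text{subject to}\quad
\sum_{P\text{ meets }X}f_P+\sum_{P\text{ contains }X}f_P\ge2\quad(X\in\mathcal X),\qquad 0\le f_P\le1.
\]
The pieces of Lemma~\ref{lem:pieces} form a feasible solution, since either one of them contains $X$ or two of them meet $X$. Hence, for every $\mathcal X$, an optimal solution $f$ satisfies
\begin{equation}\label{eq:lp}
\sum_P|P|f_P\le(1+2/K)\OPT.
\end{equation}

We describe a selection of pieces by variables $\sigma_P$ and put
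\[\none(X)=\prod_{P\text{ meets }X}(1-\sigma_P),\qquad \all(X)=1-\prod_{P\text{ contains }X}(1-\sigma_P).\]
For Boolean $\sigma$, these indicate that no selected piece meets $X$ and that some selected piece contains $X$. For $X\in\mathcal X$, let $a(X)=\min\{1,\sum_{P\text{ contains }X}f_P\}$. The pieces meeting $X$ have total weight at least $2-a(X)$. So at the point $\sigma=\lambda f$, where $0\le\lambda\le1$,
\begin{equation}\label{eq:sample}
\none(X)\le e^{-\lambda(2-a(X))},\qquad \all(X)\ge1-e^{-\lambda a(X)}.
\end{equation}

We round such points as in the method of conditional expectations. If a function on a unit cube is concave in each coordinate separately, then the coordinates can be set to $0$ or $1$, one at a time, without increasing its value.

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Identify each cycle with its set of strings. Given a selection of pieces, take their closed walks. Add every cycle that no selected piece contains, and root every cycle that no selected piece meets. This gives a superstring of length at most
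\[\sum_P|P|\sigma_P+\sum_{C\in\mathcal C}\bigl(w(C)(1-\all(C))+o(C)\none(C)\bigr).\]
This function is multilinear, so it suffices to bound it at one fractional point. Let $f$ be optimal for $\LP(\mathcal C)$, and take $\sigma=\lambda f$ with $\lambda=0.35$. By~\eqref{eq:sample}, the term of a cycle with $a=a(C)$ is at most
\[w(C)\bigl(e^{-\lambda a}+e^{-\lambda(2-a)}\bigr)+e^{-\lambda}\max\{0,o(C)-w(C)\}.\]
By convexity in $a$, the coefficient of $w(C)$ is at most $\max\{1+e^{-2\lambda},2e^{-\lambda}\}<1.497$. Also, $e^{-\lambda}<0.71$. It remains to use $W\le\OPT$, the bound~\eqref{eq:lp}, and $0.35(1+2/K)+1.497<1.85$.
\end{proof}

\section{Connecting Repetitive Cycles}\label{sec:periodic}

The sum in Theorem~\ref{thm:simple} can be close to $\OPT$, so repetitive cycles need a cheaper connection than direct rooting. In this section, we replace the cycle cover by a family of loops and prepare such connections. Nothing here depends on which pieces will be selected.

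\subsection{Finding a Host}

Solve $\LP(\mathcal X)$ for the family of all singletons. In the solution $f$, the pieces in which a given input occurs have total weight at least $1$. Let $\#$ be a new letter and put
\[\mu(v)=\sum_P f_P\cdot(\text{number of occurrences of $v$ in }\#P\#).\]
Let $m(v)=\lfloor\mu(v)\rfloor$ for nonempty $v\in V$, and $m(v)=0$ outside $V$. The inequalities of Lemma~\ref{lem:counts} hold for $\mu$, and hence for $m$. We call the resulting loops the \emph{base loops}. Writing $p_Z$ for the period of a loop $Z$, we get from~\eqref{eq:lp} that
\begin{equation}\label{eq:base}
\sum_{\text{base loops }Z}p_Z\le(1+2/K)\OPT.
\end{equation}

Denote the base loops on a text $A$ by $Z_0,Z_1,\dotsc$, from the highest to the lowest. By convention, a loop $Z_k$ that does not exist covers nothing. All covered strings belong to $V$, and every input is covered. By~\eqref{eq:maximal}, every input is therefore a window of the highest loop on some text. We call a window that spells an input an \emph{input window}.

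The \emph{$k$-reduction} of an interval $[i,j)$ in a text of period $p$ is $[i,j-kp)$. The next lemma says that a reduction missed by $Z_k$ is found on another loop, or in another alignment.

\begin{lemma}\label{lem:host}
Let $A$ be a text of period $p$ whose loop $Z_0$ has an input window. Let $v$ be an interval covered by $Z_0$, and let $k\ge1$. Suppose that the $k$-reduction $s$ of $v$ is nonempty and is not covered by $Z_k$. Then some base loop can be shifted so that its text is unequal to $A$, but agrees with $A$ on a window $x\supseteq s$ of that loop.
\end{lemma}

\begin{proof}
A \emph{bracket} of $[a,b)$ is a string $\alpha A[a,b)\beta$ with letters $\alpha\ne A(a-1)$ and $\beta\ne A(b)$, possibly equal to $\#$. Let $g(a,b)\ge0$ be the sum of $\mu-m$ over the brackets of $[a,b)$. Note that $g(a+p,b+p)=g(a,b)$. For a nonempty interval $I$, let $B(I)$ be the sum, over all $[a,b)\supseteq I$, of the values of $m$ on the brackets of $[a,b)$. Every occurrence of the string $I$ in $\#P\#$ extends to the nearest mismatches with $A$ in exactly one way. Therefore,
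\[G(I):=\sum_{[a,b)\supseteq I}g(a,b)=\mu(I)-B(I).\]

Now take a covered occurrence of the string $I$ on a base loop and align it with $I$. Call it \emph{blocked} if it extends to a bracket covered by that loop. By Lemma~\ref{lem:counts}(b), exactly $B(I)$ occurrences are blocked. Thus, for $I\in V$, the number of unblocked ones is $m(I)-B(I)=\lfloor G(I)\rfloor$. The occurrence $v$ on $Z_0$ is unblocked, so $G(v)\ge1$.

Write $s=[i,j)$ and choose an input window $t=[l,r)$ of $Z_0$ with $l\le i<l+p$. Then $j+kp\le z_0(l+p)=r+p$. In each piece in which $t$ occurs, align its last occurrence with $[l,r)$. It extends to a bracket of an interval $[a,b)$ with $a\le l$ and $r\le b<r+p$. By~\eqref{eq:maximal}, $m$ vanishes on all such brackets. Hence,
\[\sum_{a\le l,\ r\le b<r+p}g(a,b)\ge1.\]
Split $[j,j+kp)$ into $k$ blocks of length $p$. Since $r\ge j+(k-1)p$, each pair $(a,b)$ of this sum can be moved to the left by a nonnegative multiple of $p$ so that $b$ falls into any prescribed block. Distinct pairs stay distinct. Consequently,
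\[G(s)-G(v)=\sum_{a\le i,\ j\le b<j+kp}g(a,b)\ge k.\]

So $s$ has at least $k+1$ unblocked occurrences. For at most $k$ of them, the aligned text equals $A$: there is at most one on each of $Z_0,\dotsc,Z_{k-1}$. Take any other one. Its maximal interval $[a,b)$ of agreement with $A$ is finite by Lemma~\ref{lem:fw}, and its loop does not cover $[a-1,b+1)$. Lemma~\ref{lem:window} gives the window $x$.
\end{proof}

\subsection{Nodes and Hubs}

Consider a text $A$ of period $p$ whose loop $Z_0$ has an input window, and choose coordinates as in Lemma~\ref{lem:rotation}. Let $r(i)$ be the largest right end of an input window of $Z_0$ that starts at or before $i$. The \emph{node} $D$ of this text is the loop with the function
\[z(i)=\min\bigl\{z_0(i),\ \max\{i+2p,\ r(i)\}\bigr\}.\]
It has three immediate properties:
\begin{itemize}
\item $D$ has the same input windows as $Z_0$;
\item $D$ covers every interval of length at most $2p$ that $Z_0$ covers;
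\item every window of $D$ longer than $2p$ lies in an input window.
\end{itemize}
Every input lies on a node, and distinct nodes have inequivalent texts.

By a \emph{$k$-reduction of $D$} we mean the $k$-reduction of one of its windows. The \emph{depth} $k_D$ is the least $k\ge1$ for which the following statement fails: all $k$-reductions of $D$ are longer than $2p$ and are covered by $Z_k$. The node \emph{owns} the base loops $Z_0,\dotsc,Z_{k_D-1}$. A base loop that no node owns is \emph{spare}. Thus,
\begin{equation}\label{eq:own}
\sum_{\text{nodes }D}k_Dp_D+\sum_{\text{spare }Z}p_Z=\sum_{\text{base loops }Z}p_Z.
\end{equation}
The \emph{port} of $D$ is the loop with the function $z(i)-(k_D-1)p$. If $k_D=1$, it is $D$ itself. Otherwise, all its windows are longer than $2p$ and are covered by every loop that $D$ owns.

Put $k=k_D$. We assign to $D$ the first of the following five types that applies. A node of type 1--4 receives a \emph{hub} $s_D$, which is a $k$-reduction of $D$. It also receives a \emph{host}, which is a base loop aligned with $A$, and a window $x_D\supseteq s_D$ of the host on which the two texts agree. Below, $q$ is the period of the host.

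\begin{description}
\item[Type 0.] \emph{$D$ has a window of length at most $p$.} Then $k=1$. For all other types, the $k$-reductions of $D$ are nonempty, and they are longer than $p$ if $k\ge2$.

\item[Type 1.] \emph{$Z_k$ covers a $k$-reduction of $D$ of length at most $2p$.} This reduction is the hub. The host is the spare loop $Z_k$, and $x_D$ is any of its windows containing the hub.

\item[Type 2.] \emph{$Z_k$ covers some $k$-reduction of $D$.} All the covered ones are longer than $2p$, so, by the choice of $k$, some $k$-reduction is not covered. Take two consecutive windows of $D$ such that exactly one of their $k$-reductions is covered. The uncovered reduction contains the covered one, so it is longer than $2p$, and its window lies in an input window $t_D$. The hub is the $k$-reduction of $t_D$, which is also uncovered. Lemma~\ref{lem:host} provides the host and $x_D$. Since $2p<|x_D|<p+q$, we have $q>p$.

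\item[Type 3.] \emph{The number $\ell=z(0)-kp$ is larger than $p$.} The hub is $[0,\ell)$. The window $[0,z(0))$ is longer than $2p$, so it lies in an input window $t_D$. Lemma~\ref{lem:host}, applied to $t_D$, provides the host and $x_D$. As $x_D\supseteq[0,p)$, Lemma~\ref{lem:rotation}(a) gives $q\ge p$, and Lemma~\ref{lem:fw} excludes equality. So $q>p$ again.

\item[Type 4.] \emph{$\ell\le p$.} Then $k=1$, and $D$ has a window of length at most $2p$. If $\ell\ge2c$, the hub is $[0,\ell)$. Otherwise, follow $D$ from the window $[0,\ell+p)$ until the two ends sum to $2c+p$. The hub is the $1$-reduction of that window; it has the form $[c-h,c+h)$ with $1\le h\le c$. In both cases, Lemma~\ref{lem:host} provides the host and $x_D$.
\end{description}

Define the \emph{size} $\omega_D$ to be $2p$ for types 1 and 2, and $p$ for types 3 and 4.

\begin{lemma}\label{lem:hub}
For a node $D$ of type 1--4, the following hold.
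\begin{enumerate}
\item[(a)] $|s_D|\le q+\min\{q,\omega_D/2\}$.
\item[(b)] If a prefix of $s_D$ occurs in a text of period $p'$ inequivalent to $A$, then its length is at most $p'+\omega_D/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For types 1 and 2, we have $|s_D|\le p+q$ and $p\le q$, which gives (a), and Lemma~\ref{lem:fw} gives (b).

For types 3 and 4, Lemma~\ref{lem:rotation} gives a number $h\le\min\{p,|s_D|\}/2$ such that every prefix as in (b) is shorter than $p'+h$. Here $h=c$ if the hub is $[0,\ell)$. This proves (b). If the text of the host is inequivalent to $A$, it also gives $|s_D|<q+h$, which implies (a). Otherwise, that text is a shift of $A$ unequal to $A$, and $|s_D|<p=q$.
\end{proof}

If the host of $D$ is owned by a node $F$, then $F$ is the \emph{parent} of $D$ and $D$ is a \emph{child} of $F$. A child of type 2 or 3 is \emph{strong}, and a child of type 4 is \emph{weak}.

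\begin{lemma}\label{lem:contact}
Let $D$ be a child of $F$. Then $F\ne D$, and the port of $F$ has a window $y_D$ with $s_D\subseteq y_D\subseteq x_D$. Moreover:
\begin{enumerate}
\item[(a)] if $k_F\ge2$, then $p_F<p_D$;
\item[(b)] if $D$ is strong, then $k_F=1$, and some closed walk of cost $k_Dp_D$ visits $y_D$ and the input $t_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $q=p_F$. The host covers everything that the port of $F$ covers. Conversely, the port covers every interval of length at most $2q$ that the host covers. In particular, it covers $s_D$, by Lemma~\ref{lem:hub}(a). Lemma~\ref{lem:window} gives $y_D$. For a strong child, $|x_D|<p+q<2q$, so the same argument lets us take $y_D=x_D$.

If $F=D$, then $q=p$, so $D$ has type 4 and is its own port. Then $y_D$ is a window of $D$ shorter than $p$, by Lemma~\ref{lem:fw}. This is impossible, since $D$ is not of type 0.

If $k_F\ge2$, then $2q<|y_D|<p+q$. This proves (a) and the first claim of (b).

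Finally, let $D$ be strong, $y_D=[a,b)$, and $t_D=[l,r)$. As $y_D$ contains the $k$-reduction of $t_D$, we have $a\le l$ and $r\le b+kp$. By~\eqref{eq:maximal}, also $b\le r$ and $l\le a+kp$. So we can sweep $A$ from $[a,b)$ through $[l,r)$ to $[a+kp,b+kp)$.
\end{proof}

\subsection{Links}

Let $h$ be a multiple of $p$. The \emph{ladder} of height $h$ at $[a,b)$ appends the next $h$ letters of $A$ and then deletes $h$ letters. It is a closed walk of cost $h$ that visits $[a,j)$ for all $b\le j\le b+h$.

The \emph{inner ladder} of $D$ is the ladder of height $(k-1)p$ at the $(k-1)$-reduction of an input window. It joins the port to an input on $D$. One more period suffices to reach the host.

\begin{lemma}\label{lem:link}
Let $D$ be a node of type 1--4, and let $y\supseteq s_D$ be an interval of $A$ that spells a string from $V$.
\begin{enumerate}
\item[(a)] Some closed walk of cost $kp$ visits $y$ and meets both $D$ and its port. We call it the \emph{link} from $D$ to $y$.
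\item[(b)] If $y$ is shorter than some window of the port, then some closed walk of cost $p$ visits $y$ and meets the port.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y=[a,b)$ and $b'=z(a-1)-(k-1)p$. Then $[a,b')$ is a window of the port, and $[a,b'+(k-1)p)$ is a window of $D$. We claim that
\[b'-p\le b\le b'+kp.\]
The hub is the $k$-reduction of a window $[i,j)$ with $i\ge a$, so $b\ge j-kp\ge z(a-1)-kp=b'-p$. If $b>b'+kp=z(a+p-1)$, then $y$ properly contains an input window starting in $[a,a+p)$, contrary to~\eqref{eq:maximal}.

For (a), take the ladder of height $kp$ at $[a,\min\{b,b'\})$. In (b), we also have $b\le b'+p$, because the lengths of the windows of the port differ by at most $p$. So height $p$ is enough.
\end{proof}

\subsection{Serving the Nodes at a Spare Loop}

A spare loop need not be part of the solution. We replace it by a rooted walk that depends on which nodes want to use it.

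\begin{lemma}\label{lem:service}
Let $U$ be a nonempty set of nodes with the same spare host $Z$ of period $q$. There is a closed walk through $\eps$ of cost at most
\[\frac32\,q+\frac14\sum_{D\in U}\omega_D\]
that visits, for every $D\in U$, a string $y$ with $s_D\subseteq y\subseteq x_D$.
\end{lemma}

\begin{proof}
Place the hubs in the text of $Z$, together with all their translates by multiples of $q$. List the inclusion-maximal intervals from left to right as $I_j=[a_j,b_j)$, $j\in\mathbb Z$. Then $I_{j+N}=I_j+q$ for some $N\ge1$, and $I_1,\dotsc,I_N$ come from $N$ distinct nodes. Let $\Omega$ be the total size of these nodes. Put $o_j=b_{j-1}-a_j$, which may be negative.

For a given $j$, sweep from an empty window through $I_j,\dotsc,I_{j+N-1}$ to an empty window. Between consecutive intervals, pass through their intersection, or cross the gap between them with windows of length at most one. This costs $b_{j+N-1}-a_j=q+o_j$. The sweep covers a translate of every hub, and $Z$ covers all its windows. By Lemma~\ref{lem:window}, it visits all the required strings. It remains to find $j$ with
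\[o_j\le q/2+\Omega/4.\]

If $N=1$, then Lemma~\ref{lem:hub}(a) gives $o_1=|I_1|-q\le\min\{q,\Omega/2\}\le q/2+\Omega/4$.

Let $N\ge2$. By Lemma~\ref{lem:hub}(a),
\[\sum_{j=1}^N o_j=\sum_{j=1}^N|I_j|-q\le(N-1)q+\frac\Omega2.\]
A positive $o_j$ is the length of a prefix of $I_j$ that occurs in the text of another node, namely the node of $I_{j-1}$. The period of a node is at most its size, so Lemma~\ref{lem:hub}(b) gives
\[\sum_{j=1}^N o_j\le\frac{3\Omega}2.\]
Combine the two bounds with weights $\theta=N/(2N-2)$ and $1-\theta$:
\[\sum_{j=1}^N o_j\le\frac{Nq}2+\Bigl(\frac32-\theta\Bigr)\Omega\le N\Bigl(\frac q2+\frac\Omega4\Bigr).\]
The last inequality is equivalent to $(N-2)(N-3)\ge0$, which holds for every integer $N$.
\end{proof}

\subsection{Opening the Cycles of Links}

Linking nodes to their parents may close a cycle that is not rooted. Replacing the link of a node by its inner ladder saves one period, and these savings pay for a connection to $\eps$.

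\begin{lemma}\label{lem:open}
Let $D_1,\dotsc,D_r$ be distinct nodes with periods $p_1,\dotsc,p_r$ such that $D_{i+1}$ is the parent of $D_i$, with indices modulo $r$. Then, for some nonempty set $J$ of indices, there is a closed walk through $\eps$ of cost at most $\sum_{i\in J}p_i$ that meets the port of $D_i$ for all $i\in J$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:contact}, $r\ge2$. Let $A_i$ be the text of $D_i$ and put $y_i=y_{D_{i-1}}$. Then $y_i$ is a window of the port of $D_i$ and also occurs in $A_{i-1}$. So $|y_i|<p_{i-1}+p_i$.

First, suppose that some $y_i$ is a substring of $y_{i+1}$. If $|y_i|<p_i$, root $y_i$ and take $J=\{i\}$. Otherwise, all occurrences of $y_i$ in $A_i$ are windows of the port of $D_i$, so an occurrence of $y_{i+1}$ in $A_i$ contains such a window. Then the shortest window of this port that starts where $y_{i+1}$ starts is a prefix of $y_{i+1}$. Root $y_{i+1}$ and take $J=\{i,i+1\}$.

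From now on, assume that this does not happen. Call $i$ \emph{shrinking} if $y_{i+1}$ is a proper substring of $y_i$, and \emph{flat} otherwise. There are at least two flat indices: if all indices other than $i$ were shrinking, then $y_i$ would be a substring of $y_{i+1}$.

For a flat $i$, there is a round trip between $y_i$ and $y_{i+1}$ of cost $p_i$. Indeed, neither string occurs in the other, so one can sweep $A_i$ from $y_i$ through $y_{i+1}$ to $y_i+p_i$. For a shrinking $i$, the port of $D_i$ and Lemma~\ref{lem:link}(b) give a round trip of cost $2p_i$.

Let $r\ge3$. We rotate the indices and choose $3\le n\le r$ so that $1$ and $n-1$ are flat and $y_1$ occurs in $A_n$. If all indices are flat, take $n=r$. Otherwise, let $n,\dotsc,r$ be a maximal run of shrinking indices; then $y_1$ is a substring of $y_n$. In both cases, $|y_1|<p_1+p_n$. The two closed walks
\[\eps\to y_1\to y_2\to\dots\to y_n\to\eps\qquad\text{and}\qquad \eps\to y_n\to\dots\to y_2\to y_1\to\eps\]
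together cost at most
\[|y_1|+|y_n|+p_1+p_{n-1}+2\sum_{i=2}^{n-2}p_i\le2\sum_{i=1}^n p_i.\]
Take the cheaper one and $J=\{1,\dotsc,n\}$.

Finally, let $r=2$, $p_1\le p_2$, and $J=\{1,2\}$. Both indices are flat. Place $y_1$, $y_2$, and $y_1+p_2$ in this order in $A_2$. The two consecutive overlaps, counted as negative for gaps, sum to $|y_1|+|y_2|-p_2$. If one of them is at least $p_1$, then the union of the two intervals also occurs in $A_1$. It is therefore shorter than $p_1+p_2$, and we root it. Otherwise, $|y_1|+|y_2|<p_2+2p_1$. Then the two walks above, with $n=2$, together cost at most $|y_1|+|y_2|+p_1<p_2+3p_1\le2(p_1+p_2)$.
\end{proof}

\section{Bound on the Approximation Ratio}\label{sec:algorithm}

In this section, we prove Theorem~\ref{thm:main}. As in Section~\ref{sec:pieces}, we complete any selection of pieces to a superstring, bound its length by a function $\Phi$, and find a fractional point where $\Phi$ is small.

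\begin{graybox}
There is one new obstacle. A node whose inputs all lie in a selected piece may still be needed by its children. Strong children make up for this: if a selected piece contains the input $t_D$ of a strong child, then Lemma~\ref{lem:contact}(b) offers a route from the parent to that piece. Weak children have short windows, so they can be rooted directly when their parent is gone.
\end{graybox}

\subsection{Completing a Selection of Pieces}

For a node $F$, let $X_F$ be the set of inputs on $F$. For $0\le\tau\le5/4$, call a strong child $D$ of $F$ \emph{$\tau$-light} if $k_Dp_D\le\tau p_F$, and \emph{$\tau$-heavy} otherwise. Put
\[X_F(\tau)=X_F\cup\{t_D: D\text{ is a $\tau$-light child of }F\}.\]
Each node gets a threshold $\tau_F\in[0,5/4]$, to be fixed later, and an auxiliary variable $\xi_F\in[0,1]$. Define the following polynomials in $\sigma$ and $\xi$:
\[u_F=\none(X_F(5/4)),\qquad \eta_F=\xi_F\all(X_F(\tau_F)),\qquad d_F=\eta_F\prod_{\substack{D\text{ a $\tau_F$-heavy}\\ \text{child of }F}}(1-u_D).\]

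At a Boolean point, call $F$ \emph{stranded} if $u_F=1$, and \emph{dropped} if $d_F=1$. All inputs on a dropped node occur in a selected piece, so such a node is not stranded. None of its strong children is stranded either. For heavy children, this is the definition. For a light child $D$, the input $t_D\in X_D$ occurs in a selected piece.

Given a Boolean point, we take the following closed walks.
\begin{enumerate}
\item The walks of the selected pieces, and all nodes that are not dropped.
\item The port of every node of depth at least $2$ that has a stranded child.
\item For every spare loop that hosts stranded nodes, the walk of Lemma~\ref{lem:service} for these nodes.
\item For every node $F$ that is not stranded, its inner ladder. If no selected piece meets $X_F$, we also take the cheapest walk of Lemma~\ref{lem:contact}(b) among the strong children $D$ whose input $t_D$ occurs in a selected piece.
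\item For every stranded node $D$, one of the following.
\begin{enumerate}
\item If $D$ has type 0, root a window of length at most $p_D$.
\item If its host is spare, link $D$ to the string $y$ provided in step~3.
\item If its parent has depth $1$ and is dropped, then $D$ is weak. Root a window of length at most $2p_D$.
\item Otherwise, the port of its parent is present. Link $D$ to $y_D$.
\end{enumerate}
\item For every cycle formed by the links of step 5(d), the walk of Lemma~\ref{lem:open}. We then replace the link of each $D_i$, $i\in J$, by its inner ladder.
\end{enumerate}

To bound the cost, put
\[
\psi_D=\begin{cases}
u_D\,\omega_D/4&\text{if the host of $D$ is spare},\\
u_D\,\eta_F\,p_D&\text{if $D$ is a weak child of a node $F$ of depth }1,\\
0&\text{otherwise}.
\end{cases}
\]
Let $\pi_F=1-\prod_{D\text{ a child of }F}(1-u_D)$ if $k_F\ge2$, and $\pi_F=0$ if $k_F=1$. Define
\begin{align*}
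\Phi={}&\sum_P|P|\sigma_P+\frac32\sum_{\text{spare }Z}p_Z+\sum_{\text{nodes }D}\psi_D\\
&+\sum_{\text{nodes }F}p_F\Bigl(k_F-d_F+\pi_F+\int_0^{5/4}\none(X_F(\tau))\,d\tau-\frac{u_F}4\Bigr).
\end{align*}
Each integral is a finite sum, since $X_F(\tau)$ changes at most once per child.

\begin{lemma}\label{lem:boolean}
At a Boolean point, steps 1--6 give a superstring of length at most $\Phi$.
\end{lemma}

\begin{proof}
Every input lies on a walk of step~1. Consider a node $F$ that is not stranded. If it is dropped, its inputs are rooted by a piece. Otherwise, $F$ shares an input with a selected piece, or step~4 joins it to such a piece. Its port, if present, is rooted through the inner ladder.

A stranded node is present and is joined to its port. In cases 5(a)--(c), it is rooted. In case 5(d), it is joined to the port of its parent. Following these links, we reach either a rooted node or a cycle. Step~6 roots the nodes $D_i$, $i\in J$, of this cycle, and its other nodes keep their links. So all the walks are rooted.

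Step~6 does not increase the cost. A node $F$, its inner ladder, and its port from step~2 cost $p_F(k_F-d_F+\pi_F)$ in total. If $F$ is not stranded, then $u_F=0$, and $p_F$ times the integral is exactly the cost of the additional walk in step~4. If $F$ is stranded, then the integral minus $u_F/4$ equals $1$. This period pays for step 5(a), for the excess of a link over the inner ladder, or for half of step 5(c). The other half of step 5(c) and the walks of step~3 are paid for by the terms $\psi_D$ and $\frac32p_Z$.
\end{proof}

\subsection{Choosing the Pieces}

\begin{lemma}\label{lem:fractional}
In polynomial time, one can find thresholds $\tau_F$ and a rational point $(\sigma,\xi)$ of the unit cube at which $\Phi\le\frac{159}{80}(1+2/K)\OPT$.
\end{lemma}

\begin{proof}
Let $f$ now be optimal for $\LP(\mathcal X)$, where $\mathcal X$ consists of the polynomially many sets $X_F(\tau)$. Take $\sigma=\frac3{10}f$ and write $a_F(\tau)=a(X_F(\tau))$. Since $e^{-0.6}<11/20$ and $e^{-0.3}<3/4$, inequalities~\eqref{eq:sample} and the convexity of the exponential give
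\begin{equation}\label{eq:linear}
\none(X_F(\tau))\le\frac{11}{20}+\frac{a_F(\tau)}5,\qquad \all(X_F(\tau))\ge\frac{a_F(\tau)}4.
\end{equation}
In particular, $u_F\le3/4$ for every node.

Choose $\tau_F$ to maximize $a_F(\tau)\prod_{D\ \tau\text{-heavy}}(1-u_D)$. By~\eqref{eq:linear}, we can choose $\xi_F\in[0,1]$ so that
\[\eta_F=a_F(\tau_F)/4\le1/4.\]
The maximum is at least the average over $[0,5/4]$, so
\[d_F\ge\frac15\int_0^{5/4}a_F(\tau)\prod_{D\ \tau\text{-heavy}}(1-u_D)\,d\tau\ge\frac15\int_0^{5/4}\Bigl(a_F(\tau)-\sum_{D\ \tau\text{-heavy}}u_D\Bigr)d\tau.\]
A strong child $D$ is $\tau$-heavy only for $\tau<k_Dp_D/p_F$. Together with~\eqref{eq:linear}, this yields
\begin{equation}\label{eq:node}
p_F\Bigl(\int_0^{5/4}\none(X_F(\tau))\,d\tau-d_F\Bigr)\le\frac{11}{16}\,p_F+\sum_{D\text{ a strong child of }F}\frac{k_D}5\,u_Dp_D.
\end{equation}

Next, let $k_F\ge2$. The expression $\pi_F-\frac14\sum_Du_D$, with the sum over the children of $F$, is multilinear in the numbers $u_D\in[0,3/4]$. Hence, it is at most $\max_{j\ge0}(1-4^{-j}-3j/16)=9/16$, where $j$ is an integer. By Lemma~\ref{lem:contact}(a),
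\begin{equation}\label{eq:port}
p_F\pi_F\le\frac9{16}\,p_F+\sum_{D\text{ a child of }F}\frac14\,u_Dp_D.
\end{equation}

Charge to a node $D$ the term $\psi_D$ and its summands in~\eqref{eq:node} and~\eqref{eq:port}. At most one of these three charges is present. We make one exception: if $D$ has a spare host and $\omega_D=2p_D$, then half of $\psi_D$ is charged to the loop $Z_{k_D}$ on the text of $D$. This loop exists because $D$ has type 1 or 2. It is spare, and no other node charges it. Thus, a spare loop $Z$ accounts for at most
\[\Bigl(\frac32+\frac14\cdot\frac34\Bigr)p_Z=\frac{27}{16}\,p_Z.\]

The charge left on $D$ is at most $\max\{1/4,k_D/5\}\,u_Dp_D$, and $\Phi$ contains the term $-u_Dp_D/4$. So a node of depth $1$ accounts for at most $(1+\frac{11}{16})p_D=\frac{27}{16}p_D$. A node of depth $k\ge2$ accounts for at most
\[\Bigl(k+\frac{11}{16}+\frac9{16}+\frac34\Bigl(\frac k5-\frac14\Bigr)\Bigr)p_D=\Bigl(\frac{23k}{20}+\frac{17}{16}\Bigr)p_D\le\frac{27}{16}\,kp_D.\]
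By~\eqref{eq:lp}, \eqref{eq:base}, and~\eqref{eq:own},
\[\Phi\le\Bigl(\frac3{10}+\frac{27}{16}\Bigr)(1+2/K)\OPT=\frac{159}{80}(1+2/K)\OPT.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix the thresholds of Lemma~\ref{lem:fractional}. We check that $\Phi$ is concave in each coordinate of the unit cube. As a function of one coordinate, each $\none(X)$ is affine and nonincreasing, while each $\eta_F$ and each $1-u_D$ is affine, nonnegative, and nondecreasing. A product of nonnegative nondecreasing affine functions is convex, so $-d_F$ and $\pi_F$ are concave. The product $u_D\eta_F$ is concave because its two affine factors have slopes of opposite signs. All other terms are affine.

Start from the point of Lemma~\ref{lem:fractional} and round the coordinates one at a time without increasing $\Phi$. Lemma~\ref{lem:boolean} then gives a superstring of length at most
\[\frac{159}{80}\cdot\frac{801}{800}\,\OPT<1.99\OPT.\]

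Both linear programs have polynomial size, and $\Phi$ can be evaluated exactly with rationals of polynomial bit length. The base loops have polynomial total cost by~\eqref{eq:base}, and their windows belong to $V$. So the hosts can be found by trying all windows and alignments. All other constructions are explicit, and the algorithm runs in polynomial time.
\end{proof}

\subsection{What Remains Open}

Increasing $K$ brings the ratio arbitrarily close to $1.9875$. The running time is a polynomial whose degree grows with $K$, so the algorithm is not practical. The natural goal for this method is ratio $1.85$ on all instances, that is, Theorem~\ref{thm:simple} without its second term. We have not proved this: the whole loss comes from connecting repetitive cycles. Our results also do not narrow the gap between $2.4$ and $3$ for the greedy algorithm.

\section*{AI disclosure}

This manuscript, including its proofs, was produced by an AI model. The proofs have not been refereed or formally verified.

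\end{document}
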